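\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\oH}{\overline H}
\newcommand{\uH}{\underline H}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Wiener criterion and game regularity]{Wiener criterion and game regularity for fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Wiener criterion characterizes the regular boundary points of fully nonlinear uniformly elliptic equations $F(D^2u,Du,x)=0$. No convexity, no homogeneity and no continuity in $x$ is assumed. For Isaacs equations, the criterion tells exactly when a player can force the game to end near a given boundary point. We also prove the Kellogg property for homogeneous operators and, under the comparison principle, the resolutivity of continuous data in every bounded open set.
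\end{abstract}

\maketitle

\section{Introduction}

Wiener \cite{wiener} characterized the boundary points at which harmonic functions attain their boundary values by the divergence of a series of capacities. His test extends to linear equations in divergence form \cite{lsw}. For the $p$-Laplacian, Maz'ya \cite{mazya} proved its sufficiency. Necessity was shown by Lindqvist and Martio \cite{lm} for $p>n-1$ and by Kilpel\"ainen and Mal\'y \cite{km} for all $p$. Labutin \cite{labutin} treated the Hessian equations. For recent work, see \cite{kim} on the Laplacian and \cite{ap} on the $p$-parabolic equation.

The same question arises for stochastic games. Peres and Sheffield \cite{ps} call a boundary point game regular if a player who starts close to it can make the game end close to it with high probability. Heino \cite{heino} proved that a measure density condition suffices in tug-of-war with noise, and pointed to wider classes of equations. Here we look for the exact condition for general nondegenerate zero-sum diffusion games. Their values solve Isaacs equations, which are uniformly elliptic but neither convex nor concave, and have no divergence structure.

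Much less is known in this setting. A measure density condition is sufficient by the theory of Krylov and Safonov \cite{ks}. Regularity depends on the operator even for linear equations \cite{miller}, so the capacity has to depend on it too. Bauman \cite{bauman} found a Wiener test for linear equations with continuous coefficients. The closest earlier work is that of Lee and Lee \cite{ll}. For homogeneous operators $F(D^2u)$, they defined a capacity through values of capacitary potentials and proved that the resulting Wiener condition is sufficient. They obtained necessity only under additional assumptions, among them concavity.

We prove that the Wiener condition is necessary and sufficient for every uniformly elliptic operator (Theorem \ref{main}). For a homogeneous $F$, the result says that $y\in\partial\Om$ is regular if and only if
$$
\sum_{j}\gamma_{1}(\Om^c,y,2^{-j})=\infty\qquad\text{and}\qquad\sum_{j}\gamma_{-1}(\Om^c,y,2^{-j})=\infty .
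$$
Here $\gamma_{\pm1}$ are relative capacities of the kind used in \cite{ll}, one for each player. The coefficients may be merely measurable, in which case the Dirichlet problem can have several solutions \cite{nad}.

The difficulty lies in the necessity. Supersolutions have no Riesz measure, the sum of two supersolutions need not be a supersolution, and the capacity can fail to be subadditive even up to a constant. In terms of the game, a player may have a good strategy for avoiding $\Om^c$ at each single scale, but has to change strategies on passing between scales. The opponent can arrange for this to happen very close to $\Om^c$. Our main tool, Lemma \ref{switch}, shows that one can nevertheless switch from one supersolution to another at a cost comparable to the \emph{infimum} of the first.

We also prove the two classical companions of Wiener's criterion. Under the comparison principle, the upper and lower Perron solutions with continuous data agree in every bounded open set (Theorem \ref{res}). This leads to a characterization of game regularity (Corollary \ref{game}). For homogeneous operators, the irregular points form a countable union of compact sets of zero capacity (Theorem \ref{kellogg}). The normalized $p$-Laplacian is discontinuous in the gradient and does not belong to our class, and we do not treat games with a fixed step size.

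Section 2 collects the background. The three theorems are proved in Sections 3, 4 and 5. In the appendix, we put the criterion in its classical form for constant coefficients and derive an explicit test for spines.

\section{Preliminaries}

Let $n\geq2$, and let $\Om\subset\R^n$ be bounded, open and non-empty. We write $B_r(x)$ for an open ball, $|\cdot|$ for Lebesgue measure, and $r_j:=2^{-j}$. Fix $0<\lambda\leq\Lambda$ and $b\geq0$. For a symmetric matrix $X$ and $p\in\R^n$, the extremal operators are
$$
P^+(X,p):=\Lambda\tr X^+-\lambda\tr X^-+b|p|,\qquad P^-(X,p):=-P^+(-X,-p).
$$
We assume throughout that $F$ is measurable in $x$, that $F(0,0,x)=0$, and that
\begin{equation}\label{ell}
P^-(X-Y,p-p')\leq F(X,p,x)-F(Y,p',x)\leq P^+(X-Y,p-p').
\end{equation}
The \emph{dual operator} $\tilde F(X,p,x):=-F(-X,-p,x)$ satisfies the same assumptions. We call $F$ \emph{homogeneous} if $F(tX,tp,x)=tF(X,p,x)$ for $t>0$, and we abbreviate $F[u]:=F(D^2u,Du,x)$. After a dyadic dilation, we may assume $b\leq\lambda$. Then
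\begin{equation}\label{cosh}
P^+\big[-\cosh|x-y|\big]\leq0\quad\text{in }\R^n
\end{equation}
for every fixed $y$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n,\lambda,\Lambda$.

We use the $L^n$-viscosity solutions of \cite{ccks}, which are the usual viscosity solutions when $F$ is continuous. A continuous function $u$ is a \emph{supersolution} if $u-\varphi$ has no local minimum in any open set where $\varphi\in W^{2,n}_{\rm loc}$ and $F[\varphi]\geq\eta$ a.e.\ for some $\eta>0$. It is a \emph{subsolution} if $-u$ is a supersolution for $\tilde F$, and a \emph{solution} if it is both. Locally uniform limits of supersolutions are supersolutions, and so are functions in $W^{2,n}_{\rm loc}$ with $F[u]\leq0$ a.e. Every supersolution satisfies $P^-[u]\leq0$ in the viscosity sense, and hence the minimum principle. The next two facts follow directly from the definition and \eqref{ell}.
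\begin{itemize}
\item[(S1)] If $u$ is a supersolution, $\psi\in W^{2,n}_{\rm loc}$ and $P^+[\psi]\leq0$ a.e., then $u+\psi$ is a supersolution.
\item[(S2)] Let $w$ be continuous. Suppose that near each point $x$ there is a supersolution $u\geq w$ with $u(x)=w(x)$. Then $w$ is a supersolution.
\end{itemize}
All our pasting of supersolutions is justified by (S2).

We recall the Krylov--Safonov estimates for radii $r\leq2$; see \cite[Chapter 4]{cc} and \cite{ks1,ks2}. There is $q=q(n,\lambda,\Lambda)>0$ such that, if $u\geq0$ and $P^-[u]\leq0$ in $B_{4r/3}$, then
\begin{equation}\label{wh}
\Big(r^{-n}\int_{B_r}u^q\,dx\Big)^{1/q}\leq C\inf_{B_r}u .
\end{equation}
In particular,
\begin{equation}\label{inf}
\inf_{B_\rho(z)}u\leq C(r/\rho)^{n/q}\inf_{B_r}u\qquad\text{whenever }B_\rho(z)\subset B_r .
\end{equation}
If $u\geq0$ and $P^+[u]\geq0$ in $B_{3r/4}$, then
\begin{equation}\label{lmp}
\sup_{B_{r/2}}u\leq C\Big(r^{-n}\int_{B_{3r/4}}u^q\,dx\Big)^{1/q}.
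\end{equation}
A bounded family of functions with $P^-[u]\leq0\leq P^+[u]$ is locally uniformly H\"older continuous.

We also need the obstacle problem for the convex operator $P^+$. Let $B$ be a ball and $\phi\in C(\overline B)$. The \emph{envelope} of $\phi$ is the largest function $\psi\leq\phi$ with $P^+[\psi]\geq0$ in $B$. It is continuous on $\overline B$, equals $\phi$ on $\partial B$, and satisfies $\psi\geq\min\phi$. In the open set $\{\psi<\phi\}$, it belongs to $W^{2,n}_{\rm loc}$ and $P^+[\psi]=0$ a.e. These are standard consequences of Perron's method \cite{cil} and of the regularity theory for $P^+$ \cite{cc,ccks}.

Since we do not assume a comparison principle for $F$, we prove the version of Perron's method that we use.

\begin{lemma}\label{perron}
Let $G\subset D$ be open. Let $\mathcal U$ be a non-empty family of supersolutions in $D$ which is uniformly bounded below and closed under minima. Suppose that $\mathcal U$ contains every supersolution that agrees with a member of $\mathcal U$ outside a closed ball contained in $G$. Then $H:=\inf\mathcal U$ is a solution in $G$, and a decreasing sequence in $\mathcal U$ converges to $H$ locally uniformly in $G$.
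\end{lemma}

\begin{proof}
By Lindel\"of's theorem, there are $w_k\in\mathcal U$ decreasing to $H$ pointwise. Let $B\Subset G$ be a ball and $\psi_k$ the envelope of $w_k$ in $B$. Extended by $w_k$, it is a supersolution by (S1) and (S2). Hence $H\leq\psi_k\leq w_k$ and $P^-[\psi_k]\leq0\leq P^+[\psi_k]$ in $B$. The H\"older estimate shows that $H$ is continuous in $G$. By Dini's theorem, the convergence is locally uniform there, so $H$ is a supersolution.

Suppose that $H$ is not a subsolution. Then some $\varphi\in W^{2,n}_{\rm loc}$ with $F[\varphi]\leq0$ a.e.\ touches $H$ strictly from above at a point $x\in G$. Replace $w_k$ by $\min\{w_k,\varphi-\delta\}$ in a small ball around $x$. For small $\delta>0$ and large $k$, this gives a member of $\mathcal U$ which is smaller than $H$ at $x$, a contradiction.
\end{proof}

Let $g\in C(\partial\Om)$. An \emph{upper function} is a supersolution $w$ in $\Om$ with $\liminf_{x\to z}w(x)\geq g(z)$ for all $z\in\partial\Om$. The \emph{upper Perron solution} $\oH g$ is the infimum of the upper functions. Lower functions and their supremum $\uH g$ are defined symmetrically. By Lemma \ref{perron}, both Perron solutions are solutions in $\Om$.

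\section{The Wiener condition is equivalent to regularity}

We bound capacitary potentials from below in Lemma \ref{lower} and from above in Lemma \ref{upper}. The two bounds together give Theorem \ref{main}.

\begin{definition}
A point $y\in\partial\Om$ is regular from below if
$$
\liminf_{x\to y}\oH g(x)\geq g(y)\quad\text{and}\quad\liminf_{x\to y}\uH g(x)\geq g(y)
$$
for all $g\in C(\partial\Om)$. It is regular if $\oH g$ and $\uH g$ tend to $g(y)$ at $y$ for all $g\in C(\partial\Om)$.
\end{definition}

Thus $y$ is regular exactly when it is regular from below for both $F$ and $\tilde F$.

\begin{definition}
Let $E\subset\R^n$ be closed, $y\in\R^n$, $0<r\leq1$ and $a>0$. A supersolution $w\geq0$ in $B_{2r}(y)$ is admissible for $(E,y,r)$ at height $a$ if $w\geq a$ in a neighborhood of $E\cap\overline B_r(y)$. The potential $V$ of $(E,y,r)$ is the infimum of the admissible functions. The capacity and the Wiener sum are
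$$
\gamma_a(E,y,r):=\inf_{B_r(y)}V,\qquad\W_a(E,y):=\sum_{j=0}^\infty\gamma_a(E,y,r_j).
$$
The same quantities for $\tilde F$ are denoted by $\gamma_{-a}$ and $\W_{-a}$.
\end{definition}

We have $0\leq V\leq a$, and $V=a$ on $E\cap\overline B_r(y)$. Outside this set, $V$ is a solution by Lemma \ref{perron}. It tends to zero on $\partial B_{2r}(y)$, since a multiple of $\cosh2r-\cosh|x-y|$ is admissible. The capacity increases with $E$, and \eqref{inf} gives
\begin{equation}\label{move}
\gamma_a(E,z,\rho)\leq C(r/\rho)^{n/q}\gamma_a(E,y,r)\qquad\text{whenever }B_\rho(z)\subset B_r(y).
\end{equation}
If $F$ is homogeneous, then $\gamma_{\pm a}=a\gamma_{\pm1}$.

In this section $B_j:=B_{r_j}(y)$. The lower bound is the usual iteration over concentric balls, as in \cite{mazya,ll,ps,heino}.

\begin{lemma}\label{lower}
Let $V$ be the potential of $(E,y,r_J)$ at height $a$. If $\W_\eta(E,y)=\infty$ for all $\eta>0$, then $V(x)\to a$ as $x\to y$.
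\end{lemma}

\begin{proof}
Let $w$ be admissible and $m_j:=\inf_{B_j}w$. Suppose that $m_k\leq a-\eta$. For $J\leq j\leq k$, the function $w-m_{j-1}$ is then admissible for $(E,y,r_j)$ at height $\eta$, so $m_j-m_{j-1}\geq\gamma_\eta(E,y,r_j)$. Summing gives $\sum_{j=J}^k\gamma_\eta(E,y,r_j)\leq a$. This fails for some $k$ independent of $w$, and hence $V\geq a-\eta$ in $B_k$.
\end{proof}

The next lemma replaces the addition of supersolutions. Its balls have a common, arbitrary center.

\begin{lemma}\label{switch}
Let $r\leq1$, and let $u\geq0$ be a supersolution in an open set $D\supset B_{2r}$. There is a continuous function $\psi\geq0$ on $\overline B_r$ with the following properties.
\begin{itemize}
\item[(i)] For every supersolution $v\geq0$ in $B_r$, the function
$$
w:=\begin{cases}\min\{u,v+\psi\}&\text{in }B_r,\\ u&\text{in }D\setminus B_r\end{cases}
$$
is a supersolution in $D$.
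\item[(ii)] In $B_{3r/4}$, we have $\psi\leq u$ and $P^-[\psi]\leq0\leq P^+[\psi]$.
\item[(iii)] $\sup_{B_{r/2}}\psi\leq C\inf_{B_r}u$.
\end{itemize}
\end{lemma}

\begin{proof}
The point is that $v+\psi$ has to be a supersolution only where it lies below $u$. This leaves room for $\psi$ to be a subsolution of the extremal equation in the whole ball, so that a weak integral bound controls it pointwise.

Choose $\phi\in C(\overline B_r)$ with $\phi\geq u$, $\phi=u$ in $B_{3r/4}$, and $\phi>u$ on $\partial B_r$. Let $\psi\geq0$ be the envelope of $\phi$. Near $\partial B_r$ we have $\psi>u$, so $w=u$ there and $w$ is continuous. If $w(x)<u(x)$, then $\psi(x)<u(x)\leq\phi(x)$ because $v\geq0$. Hence $P^+[\psi]=0$ near $x$, and $w=v+\psi$ is a supersolution near $x$ by (S1). At all other points, $u$ touches $w$ from above. Now (S2) gives (i).

In $B_{3r/4}$ we have $\psi\leq\phi=u$. Taking $v=0$ in (i) shows that $\psi$ is a supersolution there, which gives (ii). Finally, \eqref{lmp} and \eqref{wh} yield
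$$
\sup_{B_{r/2}}\psi\leq C\Big(r^{-n}\int_{B_{3r/4}}\psi^q\,dx\Big)^{1/q}\leq C\Big(r^{-n}\int_{B_r}u^q\,dx\Big)^{1/q}\leq C\inf_{B_r}u.\qedhere
$$
\end{proof}

Observe that $w\geq\min\{u,v\}$ in $B_r$, and that $v$ is not multiplied by any constant. Therefore the costs of repeated switches only add up.

\begin{lemma}\label{upper}
Let $V$ be the potential of $(E,y,r_J)$ at height $a$. For all $k\geq J$,
$$
\inf_{B_k}V\leq C\sum_{j=J}^k\gamma_a(E,y,r_j).
$$
\end{lemma}

\begin{proof}
Let $\eta>0$ and $c_j:=\gamma_a(E,y,r_j)+\eta$. Choose $w_j$ admissible for $(E,y,r_j)$ with $\inf_{B_j}w_j\leq c_j$. By \eqref{inf}, we have $\inf_{B_{j+1}}w_j\leq Cc_j$.

We construct functions $z_j$, admissible for $(E,y,r_j)$, by downward induction from $z_k:=w_k$. Given $z_{j+1}$, apply Lemma \ref{switch} in the ball $B_{j+1}$ with $u=w_j$ and $v=z_{j+1}$, and call the resulting supersolution $z_j$. It equals $w_j$ outside $B_{j+1}$ and is at least $\min\{w_j,z_{j+1}\}$ inside. Both $w_j$ and $z_{j+1}$ are at least $a$ near $E\cap\overline B_{j+1}$, so $z_j$ is admissible. Moreover,
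$$
z_j\leq z_{j+1}+Cc_j\quad\text{in }B_{j+2}.
$$
Consequently, $V\leq z_J\leq w_k+C\sum_{j=J}^{k-1}c_j$ in $B_{k+1}$. Take the infimum over $B_{k+1}$ and let $\eta\to0$.
\end{proof}

\begin{theorem}\label{main}
A point $y\in\partial\Om$ is regular from below if and only if $\W_a(\Om^c,y)=\infty$ for all $a>0$. It is regular if and only if
$$
\sum_{j=0}^\infty\gamma_a(\Om^c,y,2^{-j})=\infty\qquad\text{for all }a\neq0 .
$$
If $F$ is homogeneous, it suffices to test $a=1$ in the first statement and $a=\pm1$ in the second.
\end{theorem}

\begin{proof}
By duality, only the first statement needs a proof.

Assume that the series diverge for all $a>0$. Let $g\in C(\partial\Om)$ and $\ell<g(y)$. Choose $r=r_J$ so that $g>\ell$ on $\partial\Om\cap\overline B_{2r}(y)$, and choose $a>0$ with $\ell-a<\min g$. Let $V$ be the potential of $(\Om^c,y,r)$ at height $a$.

If $w$ is an upper function, extend $\min\{w,\ell\}$ by $\ell$ to $B_{2r}(y)\setminus\Om$. The extension equals $\ell$ near this set, so it is a supersolution in $B_{2r}(y)$. After subtracting $\ell-a$, it becomes admissible. Thus $\oH g\geq V+\ell-a$ in $\Om\cap B_{2r}(y)$. On the other hand, $V$ extended by zero is a subsolution in $\Om$, and $V+\ell-a$ is a lower function. Thus $\uH g\geq V+\ell-a$ as well. By Lemma \ref{lower}, both Perron solutions have lower limit at least $\ell$ at $y$. Since $\ell<g(y)$ was arbitrary, $y$ is regular from below.

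Conversely, assume that $\W_a(\Om^c,y)<\infty$ for some $a>0$. By Lemma \ref{upper}, there is $r=r_J$ such that the potential $V$ of $(\Om^c,y,r)$ satisfies $\inf_{B_k}V<a/2$ for all $k\geq J$. Since $V=a$ on $\overline B_r(y)\setminus\Om$, we get
\begin{equation}\label{thin}
\liminf_{\Om\ni x\to y}V(x)\leq a/2 .
\end{equation}
By \eqref{cosh}, there is a supersolution $f=k_1-k_2\cosh|x-y|$ in $\R^n$ with $f\geq a$ on $\overline B_r(y)$ and $f<0$ on $\partial B_{2r}(y)$. Choose $g\in C(\partial\Om)$ with $g\leq g(y)=a$ and with $g\leq\min\{0,f\}$ outside $B_r(y)$. For any admissible $w$, the function equal to $\min\{w,f\}$ in $B_{2r}(y)$ and to $f$ elsewhere is an upper function for $g$. Hence $\oH g\leq V$ near $y$. By \eqref{thin}, $y$ is not regular from below.
\end{proof}

By \eqref{wh}, we have $\gamma_a(E,y,r)\geq c|a|\,(r^{-n}|E\cap B_r(y)|)^{1/q}$. Thus under a measure density condition the terms of the series do not even tend to zero. Also, supersolutions for $F$ and for $\tilde F$ are supersolutions for $P^-$. Hence a point is regular for \emph{all} operators satisfying \eqref{ell} if and only if the single series $\W_1(\Om^c,y)$ for $P^-$ diverges.

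\section{Resolutivity and game regularity}

We say that $F$ satisfies the \emph{comparison principle} if a subsolution lies below a supersolution in a bounded open set whenever both are continuous up to the boundary and are so ordered there. This holds, for instance, if $F$ is independent of $x$ or is an Isaacs operator with Lipschitz coefficients \cite{il}. It implies $\uH g\leq\oH g$. The opposite inequality is the one affected by irregular points, and it turns out to hold always.

\begin{theorem}\label{res}
For every bounded open set $\Om$ and every $g\in C(\partial\Om)$, we have $\oH g\leq\uH g$. If $F$ satisfies the comparison principle, then $\oH g=\uH g=:Hg$.
\end{theorem}

\begin{proof}
We construct a solution $h$ as a limit of functions $h_m$ which stay close to $g$ near $\partial\Om$. Near the points where $h$ falls too far below $g$, the functions $h_m$ turn out to be supersolutions. Switching between $h$ and $h_m$ then produces an upper function. Constants in this proof may depend on all the fixed data.

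\emph{Step 1: the approximation.} A uniformly small change of $g$ changes the Perron solutions by at most the same amount, so we may assume $g\in C^\infty(\R^n)$. Fix $\eps>0$ and a ball $B\supset\overline\Om$. Set
$$
M:=\max_{\overline B}|g|,\qquad\Om_m:=\{x\in\Om:\dist(x,\partial\Om)>1/m\},
$$
and $\pi(s):=\max\{s-\eps,0\}+\min\{s+\eps,0\}$. The function $\pi$ is Lipschitz and nondecreasing. By the existence theorem for proper uniformly elliptic equations with measurable coefficients \cite{ckls}, for any $N_m>0$ there is an $L^n$-viscosity solution $h_m\in C(\overline B)$ of
$$
F[h_m]=N_m\chi_{B\setminus\Om_m}\,\pi(h_m-g)\ \text{ in }B,\qquad h_m=g\ \text{ on }\partial B .
$$
It is a solution in $\Om_m$, a subsolution in $\{h_m>g-\eps\}$, and a supersolution in $\{h_m<g+\eps\}$. The maximum principle gives $|h_m|\leq M$.

Take $0\leq\theta\in C_c^\infty(\Om)$ with $\theta=2M$ on $\overline\Om_m$. If the maximum of $h_m-g-\theta$ exceeds $2\eps$, it is attained in $B\setminus\overline\Om_m$. Near the maximum point, the right-hand side of the equation is then at least $N_m\eps$. This is impossible once $N_m\eps>\sup_BP^+[g+\theta]$. The same reasoning applies from below, so we can fix $N_m$ such that
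\begin{equation}\label{close}
|h_m-g|\leq2\eps\quad\text{near }\partial\Om .
\end{equation}
After passing to a subsequence, $h_m$ converges locally uniformly in $\Om$ to a solution $h$. We show that $\oH g\leq h+2\eps$. By duality, also $\uH g\geq h-2\eps$, and the theorem follows as $\eps\to0$.

\emph{Step 2: the exceptional set.} Consider the compact set
$$
E:=\{y\in\partial\Om:\liminf_{x\to y}h(x)\leq g(y)-2\eps\}.
$$
We claim that there is an open set $G$ with $E\subset G\Subset B$ in which $h_m$ is a supersolution for all large $m$.

Let $y\in E$, and choose $r\leq1$ such that $B_r(y)\Subset B$ and $|g-g(y)|<\eps/2$ in $B_r(y)$. The functions $(h_m-g(y))^+$ and $(g(y)-h_m)^+$ both satisfy $P^+[\,\cdot\,]\geq0$ in $B_r(y)$. For each $\rho\leq r$, one of them, say $z$, vanishes on at least half of $B_{\rho/2}(y)$. Applying \eqref{wh} to $\sup_{B_\rho(y)}z-z$ gives $\sup_{B_{\rho/2}(y)}z\leq(1-c)\sup_{B_\rho(y)}z$. By iteration,
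$$
\sup_{B_\rho(y)}(h_m-g(y))^+\cdot\sup_{B_\rho(y)}(g(y)-h_m)^+\leq\eps^2/2
$$
for some $\rho\in(0,r)$ independent of $m$. Since $y\in E$, the second factor is at least $\eps$ for large $m$. Then $h_m\leq g(y)+\eps/2<g+\eps$ in $B_\rho(y)$, so $h_m$ is a supersolution there. Finitely many such balls cover $E$, which proves the claim.

\emph{Step 3: the switch.} Choose a smooth $\sigma:\R^n\to[-2,2]$ with $\sigma=-2$ near $E$ and $\sigma=2$ outside $G$. Choose a smooth $\zeta:\R\to[0,\infty)$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta(2)=2M+1$. For $0<t<1$ and large $m$, define in $\Om$
$$
w_1:=h_m+t\sigma+\zeta(\sigma),\qquad w_2:=h+\zeta(-\sigma).
$$
Then $w_1<w_2$ near $E$, and $w_2<w_1$ outside $G$. The open sets $A_m:=\{x\in\Om:|h_m-h|>t/2\}$ satisfy $|A_m|\to0$.

Let $C_0\geq0$ be an upper bound in $B$ for $P^+[\sigma]$, $P^+[\zeta(\sigma)]$ and $P^+[\zeta(-\sigma)]$. By \cite[Section 3]{ccks}, there is $\xi\in W^{2,n}_{\rm loc}(B)\cap C(\overline B)$ with
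$$
P^+[\xi]=-C_0(t+\chi_{A_m})\ \text{ a.e.\ in }B,\qquad\xi=0\ \text{ on }\partial B .
$$
The Aleksandrov--Bakelman--Pucci estimate gives $0\leq\xi\leq C(t+|A_m|^{1/n})$, with $C$ independent of $t$ and $m$.

We check with (S2) that $w:=\min\{w_1,w_2\}+\xi$ is a supersolution in $\Om$. Suppose first that $w_1(x)\leq w_2(x)$. Then $x\in G$, so $h_m$ is a supersolution near $x$. If $x\in A_m$, then $P^+[t\sigma+\zeta(\sigma)+\xi]\leq0$ near $x$, because $P^+$ is subadditive. If $x\notin A_m$, then $\sigma(x)<1$, for otherwise $w_1(x)-w_2(x)\geq t/2$. Thus $\zeta(\sigma)=0$ near $x$, and the same inequality holds. In both cases, $w_1+\xi$ is a supersolution near $x$ by (S1). Suppose next that $w_2(x)\leq w_1(x)$. Then either $x\in A_m$ or $\sigma(x)>-1$, and in the same way $w_2+\xi$ is a supersolution near $x$.

By \eqref{close}, we have $w_1\geq g-2\eps-2t$ near $\partial\Om$. The lower limit of $w_2$ is at least $g-2\eps$ on $\partial\Om\setminus E$, and near $E$ the minimum equals $w_1$. Hence $w+2\eps+2t$ is an upper function. At each point one of $\zeta(\sigma)$ and $\zeta(-\sigma)$ vanishes, so
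$$
\oH g\leq\max\{h,h_m\}+2\eps+4t+C(t+|A_m|^{1/n}).
$$
Letting $m\to\infty$ and then $t\to0$ gives $\oH g\leq h+2\eps$.
\end{proof}

We now turn to games. Two players choose controls $\alpha_t$ and $\beta_t$ with values in compact metric spaces, and the game position follows
$$
dX_t=\sigma^{\alpha_t\beta_t}(X_t)\,dW_t+\mu^{\alpha_t\beta_t}(X_t)\,dt,
$$
where $W$ is a Brownian motion. The coefficients are bounded, continuous, and Lipschitz in $x$ uniformly in the controls. The matrices $A^{\alpha\beta}:=\frac12\sigma^{\alpha\beta}(\sigma^{\alpha\beta})^T$ have eigenvalues in $[\lambda,\Lambda]$. Player 1 uses a nonanticipating strategy for $\alpha$ against an arbitrary control $\beta$, and receives $g(X_\tau)$ at the exit time $\tau$. In a smooth bounded domain with continuous $g$, the value is the solution of the Dirichlet problem for the homogeneous operator
$$
F(X,p,x)=\inf_\beta\sup_\alpha\big(\tr(A^{\alpha\beta}(x)X)+\mu^{\alpha\beta}(x)\cdot p\big);
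$$
see \cite{fs,krylov}. For an arbitrary $\Om$, we play in smooth open sets $D_m\Subset\Om$ increasing to $\Om$. The following adapts the definition in \cite{ps,heino}.

\begin{definition}
A point $y\in\partial\Om$ is game regular for Player 1 if for all $\delta,\eta>0$ there is $\delta_0>0$ with the following property. From each $x\in\Om\cap B_{\delta_0}(y)$ and for all large $m$, Player 1 has a strategy under which the game in $D_m$ ends in $B_\delta(y)$ with probability at least $1-\eta$, whatever Player 2 does.
\end{definition}

\begin{corollary}\label{game}
For every $g\in C(\overline\Om)$, the values of the games in $D_m$ converge to $Hg$ in $\Om$. A point $y\in\partial\Om$ is game regular for Player 1 if and only if $\W_1(\Om^c,y)=\infty$.
\end{corollary}

\begin{proof}
Let $u_m$ be the value in $D_m$. If $w$ is an upper function and $\eta>0$, then $w+\eta\geq g$ on $\partial D_m$ for large $m$, so $u_m\leq w+\eta$. The same argument for lower functions and Theorem \ref{res} give $u_m\to Hg$.

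Game regularity therefore implies $\liminf_{x\to y}Hg(x)\geq g(y)$ for all $g$. For the converse, use a payoff with $0\leq g\leq\chi_{B_\delta(y)}$ and $g(y)=1$. Thus game regularity is the same as regularity from below, and Theorem \ref{main} applies.
\end{proof}

\section{Irregular points have zero capacity}

In this section $F$ is homogeneous, all heights equal one, and $\gamma:=\gamma_1$. A compact set $E$ has \emph{zero capacity} for $F$ if $\gamma(E,y,r)=0$ for all $y$ and $r$. For any compact $E$, let $E_0$ be the complement of the union of the balls $B_r(y)$ with $\gamma(E,y,r)=0$. It is a compact subset of $E$.

\begin{lemma}\label{zeroone}
Assume that $\gamma(E,y,r)>0$. Let $V$ be the potential of $(E,y,r)$, and set $E':=E\cap\overline B_r(y)$ and $G:=B_{2r}(y)\setminus E'$. Then $\sup_GV=1$ and $E'\cap E_0\neq\emptyset$.
\end{lemma}

\begin{proof}
By \eqref{wh} in $B_{3r/2}(y)$, the potential does not vanish identically in $G$. We show that it would if either claim failed.

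Suppose that $\sup_GV<s<1$. Let $x\in G$, and let $w$ be admissible. Choose an open set $O$ with $E'\subset O\Subset B_{2r}(y)$, $x\notin\overline O$, and $w\geq1$ on $\overline O$. By Lemma \ref{perron}, some admissible $w'$ satisfies $w'<s$ on $\partial O$. The function equal to $w'$ in $O$ and to $\min\{w',sw\}$ elsewhere is admissible. Hence $V(x)\leq sw(x)$. Taking the infimum over $w$ gives $V(x)=0$.

Suppose next that $E'\cap E_0=\emptyset$, and let $z\in E'$. By \eqref{move}, there is $\rho$ with $B_{2\rho}(z)\Subset B_{2r}(y)$ and $\gamma(E',z,\rho)=0$. By \eqref{inf}, the potential of $(E',z,\rho)$ has infimum zero in every ball inside $B_\rho(z)$. It is continuous off $E'$ and equals one on $E'\cap B_\rho(z)$. Therefore it vanishes in $B_\rho(z)\setminus E'$, and this set is dense in $B_\rho(z)$.

Let $w_k$ be admissible for $(E,y,r)$ and decrease to $V$ in $G$. Let $\psi_k$ be given by Lemma \ref{switch} for $u=w_k$ in $B_\rho(z)$. If $v$ is admissible for $(E',z,\rho)$, the function in Lemma \ref{switch}(i) is admissible for $(E,y,r)$, so $V\leq v+\psi_k$. Taking the infimum over $v$, we obtain
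$$
V\leq\psi_k\leq w_k\quad\text{in }B_{3\rho/4}(z)\setminus E'.
$$
By Lemma \ref{switch}(ii), a subsequence of $\psi_k$ converges uniformly near $z$. It follows that $V|_G$ extends continuously to $B_{2r}(y)$, and that the extension satisfies $P^+[\,\cdot\,]\geq0$. It vanishes on $\partial B_{2r}(y)$, so $V=0$ in $G$ by the maximum principle.
\end{proof}

\begin{lemma}\label{point}
If a compact set $E$ does not have zero capacity, then $\W_1(E,z)=\infty$ for some $z\in E$.
\end{lemma}

\begin{proof}
We find a fixed amount of the Wiener sum at arbitrarily small scales near any point of $E_0$, and then iterate. By Lemma \ref{zeroone}, $E_0\neq\emptyset$. We claim that for every $z\in E_0$ and $J\geq4$ there is $z'\in E_0$ with
\begin{equation}\label{block}
|z'-z|\leq4r_J\qquad\text{and}\qquad\sum_{j\geq J-3}\gamma(E,z',r_j)\geq c .
\end{equation}
Let $V$ be the potential of $(E,z,r_J)$. By Lemma \ref{zeroone}, there is $x\in B_{2r_J}(z)$ at which $V$ is continuous and $V(x)>1/2$. Every function admissible for $(E,x,r_{J-2})$ is admissible for $(E,z,r_J)$. Hence Lemma \ref{upper}, with center $x$ and $k\to\infty$, gives
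$$
\tfrac12\leq C\sum_{j\geq J-2}\gamma(E,x,r_j).
$$
Let $z'$ be a point of $E_0$ nearest to $x$, so that $|x-z'|<2r_J$. The terms with $r_j<|x-z'|$ vanish by Lemma \ref{zeroone}. The others are at most $C\gamma(E,z',r_{j-1})$ by \eqref{move}. This proves \eqref{block}.

Start from any $z_0\in E_0$ and $J_1=4$. Obtain $z_i$ from $z_{i-1}$ and $J_i$ by \eqref{block}. Choose $k_i\geq J_i$ with $\sum_{j=J_i-3}^{k_i}\gamma(E,z_i,r_j)\geq c/2$, and put $J_{i+1}:=k_i+5$. The points $z_i$ converge to some $z\in E$, and $|z-z_i|\leq8r_{J_{i+1}}\leq r_{k_i}$. By \eqref{move},
$$
\sum_{j=J_i-4}^{k_i-1}\gamma(E,z,r_j)\geq c/C\qquad\text{for all }i.
$$
These ranges of indices are disjoint, so $\W_1(E,z)=\infty$.
\end{proof}

\begin{theorem}\label{kellogg}
If $F$ is homogeneous, the points of $\partial\Om$ that are not regular from below form a countable union of compact sets of zero capacity for $F$. Hence the irregular points form a countable union of compact sets, each of zero capacity for $F$ or for $\tilde F$.
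\end{theorem}

\begin{proof}
For $N\in\mathbb N$, let $K_N$ be the closure of $\{y\in\partial\Om:\W_1(\Om^c,y)\leq N\}$. Applying \eqref{move} to partial sums gives
$$
\W_1(K_N,z)\leq\W_1(\Om^c,z)\leq1+CN\qquad\text{for all }z\in K_N .
$$
By Theorem \ref{main}, the union of the sets $K_N$ is exactly the set of points that are not regular from below. Each $K_N$ has zero capacity by Lemma \ref{point}.
\end{proof}

\appendix
\section{Capacity estimates for constant coefficients}

Let $F=F(D^2u)$ be homogeneous, and let constants depend on $F$. Armstrong, Sirakov and Smart \cite{ass} associate to $F$ a fundamental solution $\Phi$ in $\R^n\setminus\{0\}$ and a scaling exponent $\alpha$. If $\alpha>0$, then $\Phi$ is positive and homogeneous of degree $-\alpha$. In this case, for compact $E$, let $\Cp(E)$ be the infimum of the numbers $t>0$ for which some supersolution $w\geq0$ in $\R^n$ satisfies $w\geq1$ near $E$ and $w\leq t\Phi$ outside a ball. This set function is translation invariant, and $\Cp(rE)=r^\alpha\Cp(E)$.

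\begin{lemma}
If $\alpha>0$, then $\gamma_1(E,y,r)$ is comparable to $r^{-\alpha}\Cp(E\cap\overline B_r(y))$. Hence $y\in\partial\Om$ is regular from below if and only if
$$
\int_0^1\frac{\Cp(\overline B_r(y)\setminus\Om)}{r^\alpha}\,\frac{dr}r=\infty .
$$
\end{lemma}

\begin{proof}
We may assume $y=0$, $r=1$ and $E\subset\overline B_1(0)$. Write $\gamma:=\gamma_1(E,0,1)$. Let $w$ and $t$ be as in the definition of $\Cp(E)$, and let $s:=\min_{|x|=1}w/\Phi$. Comparison gives $w\geq s\Phi$ for $|x|\geq1$. Thus $s\leq t$, and $\gamma\leq Ct$.

Conversely, by \eqref{wh} and Harnack's inequality, the potential is at most $C\gamma$ on the annulus $A:=\{5/4\leq|x|\leq7/4\}$. For any $m>C\gamma$, Lemma \ref{perron} gives an admissible $w$ with $w\leq m$ on $A$. Fix $R>2$ with $2\max_{|x|=R}\Phi\leq\min_{|x|=2}\Phi$. Set
$$
f:=m(2R^2-|x|^2),\qquad k:=f|_{\{|x|=7/4\}},\qquad t:=2mR^2/\min_{|x|=2}\Phi .
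$$
The spheres of radii $5/4$, $7/4$, $2$ and $R$ divide $\R^n$ into five regions. Use on them, from the inside out, the functions
$$
w+k,\qquad\min\{w+k,f\},\qquad f,\qquad\min\{f,t\Phi\},\qquad t\Phi .
$$
These agree on the spheres, so by (S2) they form a nonnegative supersolution in $\R^n$. It is at least one near $E$, and hence $\Cp(E)\leq t\leq Cm$.
\end{proof}

For Pucci's operator $P^-$ with $b=0$, we have $\Phi=|x|^{-\alpha}$ with $\alpha=\frac\Lambda\lambda(n-1)-1$ whenever this number is positive. If $\alpha>n$, covering a ball by small balls shows that $\Cp$ is not subadditive, even up to a constant.

Finally, let $n\geq3$, write $x=(x',x_n)$, and consider the spine
$$
T:=\{x:0\leq x_n\leq1,\ |x'|\leq\omega(x_n)\},
$$
where $\omega$ is continuous and nondecreasing, and $0<\omega(t)\leq t$ for $t>0$. Let $\kappa$ be the scaling exponent of the operator in $\R^{n-1}$ obtained by applying $F$ to functions of $x'$.

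\begin{lemma}
If $\kappa>0$, the origin is regular from below for $B_1(0)\setminus T$ if and only if
\begin{equation}\label{spine}
\int_0^1\Big(\frac{\omega(t)}t\Big)^\kappa\,\frac{dt}t=\infty .
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{main}, it suffices to prove
$$
c\big(\omega(r/4)/r\big)^\kappa\leq\gamma_1(T,0,r)\leq C\big(\omega(r)/r\big)^\kappa .
$$
Let $\Psi(x')$ be the fundamental solution in $\R^{n-1}$ with $\max_{|x'|=1}\Psi=1$. The admissible function $\min\{1,C\omega(r)^\kappa\Psi(x')\}$ gives the upper bound.

For the lower bound, put $\delta:=c_0\,\omega(r/4)/r$ with a small $c_0\in(0,1)$, and rescale to $r=1$. Let $w$ be admissible and $u:=\min\{1,\delta^\kappa\Psi(x')\}$. In the ball $B_{1/4}(e_n/2)$, the inequality $u>w$ forces $|x'|>\delta$, and there $u$ is a solution. Hence $P^+[(u-w)^+]\geq0$ in this ball, by \cite[Theorem 5.3]{cc}. Since $(u-w)^+\leq u$ and $u$ is a supersolution, \eqref{lmp} and \eqref{wh} give
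$$
u-w\leq C_1\delta^\kappa\quad\text{in }B_{1/8}(e_n/2).
$$
Choose $c_0$ so that $2C_1c_0^\kappa\leq1$, and $\rho>0$ so that $\Psi\geq2C_1$ for $|x'|<\rho$. Then $w\geq C_1\delta^\kappa$ in $B_{1/8}(e_n/2)\cap\{|x'|<\rho\}$. Now \eqref{wh} yields $\inf_{B_1(0)}w\geq c\delta^\kappa$.
\end{proof}

For the Laplacian with $n\geq4$, we have $\kappa=n-3$, and \eqref{spine} is the classical test \cite{im}. By the observation after Theorem \ref{main}, the tip of the spine is regular for all operators satisfying \eqref{ell} with $b=0$ exactly when \eqref{spine} holds with $\kappa=\frac\Lambda\lambda(n-2)-1$, provided that this number is positive.

\end{document}
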